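# The unobstructed immersed Weinstein 2-category and Morita theory of Lagrangian correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an $(\infty,2)$-category whose objects are arbitrary compact symplectic manifolds, whose morphisms are unobstructed immersed Lagrangian correspondences and their Hofer limits, and whose 2-morphisms are Floer cochains. We also construct the 2-functor sending a manifold to its Fukaya category. This proves a statement which Fukaya formulated informally. The main new result is a Morita theorem: after completion, the Fukaya category of $-X\times Y$ is the category of *all* continuous functors from the Fukaya category of $X$ to that of $Y$. No nondegeneracy assumption is made. It follows that the completed Fukaya category of every compact symplectic manifold is smooth and proper. Coefficients are taken in an extension of the Novikov ring, in the sense of almost mathematics.

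## 1 Introduction

The goal of this paper is to construct Weinstein's symplectic category [We], as a 2-category enriched in Floer complexes, for all compact symplectic manifolds, and to determine its morphism categories.

Building on [FOOO1, AJ], Fukaya [F] proved that geometric composition preserves unobstructedness, and associated a filtered $A_\infty$ functor to each unobstructed immersed Lagrangian correspondence. In [F, Informal Summary 1.2] he describes these results as the existence of a 2-functor. In [F, §18.1] he gives three reasons why this description is not a theorem there.

- **(A)** The $A_\infty$ categories are defined only for finite clean collections of Lagrangians.
- **(B)** Compositions are defined only under transversality assumptions.
- **(C)** The compatibilities hold up to homotopy equivalences, with no higher coherence.

We resolve all three. The key is to show that nothing is lost when a Lagrangian correspondence is regarded as a functor.

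We first describe the coefficients. Let $\Lambda_0$ be the Novikov ring over $\mathbb R$, and let $R\supset\Lambda_0$ be the ultrapower specified in §3.1. It is a valuation ring. For a complex $C$ of $R$-modules, write $C/T^a$ for the cone of $T^a$. Call $C$ *null* if $T^\varepsilon$ annihilates $H(C/T)$ for every real $\varepsilon>0$. Let $\mathcal V$ be the derived $\infty$-category of $\mathbb Z_2$-graded $R$-modules modulo null complexes. Thus we complete $T$-adically and discard torsion of infinitesimal length. We do not invert $T$.

An *object* of $X$ is an immersed Lagrangian with a relative spin structure and a bounding cochain. A geometric composition is *good* if it is transversal and has clean self-intersection. In any $\Lambda_0$-linear category, let $d(A,B)$ be the infimum of those $\varepsilon$ for which there are morphisms $A\rightleftarrows B$ with both composites equal to $T^\varepsilon$. This is the Hofer distance of [F, Definition 15.2].

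**Theorem 1.1.** *To each compact symplectic manifold $X$ one can associate a presentable $\mathcal V$-linear $\infty$-category $\mathcal D(X)$, generated by objects $[K]$, one for each object $K$ of $X$. For each finite clean collection $\mathbb L$, the assignment $K\mapsto[K]$ extends to a functor $\mathfrak{Fukst}(X,\mathbb L)\otimes R\to\mathcal D(X)$ which induces equivalences in $\mathcal V$ on morphism complexes.*

This settles (A), and its proof in Section 3 is formal. The next theorem is our main result. We write $\mathrm{Fun}$ for the category of *continuous*, that is, colimit preserving and $\mathcal V$-linear, functors.

**Theorem 1.2.** *Let $X$ and $Y$ be compact symplectic manifolds.*

1. *The correspondence tri-module of [F] induces an equivalence*
$$\mathcal D(-X\times Y)\ \simeq\ \mathrm{Fun}(\mathcal D(X),\mathcal D(Y)),\qquad [K]\mapsto W_K .$$
2. *If $K\circ L$ is good, then $W_K[L]\simeq[K\circ L]$.*
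3. *If $K'\circ K$ is good, then $W_{K'}W_K\simeq W_{K'\circ K}$. For arbitrary $K$ and $K'$, the functor $W_{K'}W_K$ is a $d$-limit of functors $W_{K''}$.*
4. *The diagonal supports an object $\Delta$ with $W_\Delta\simeq\mathrm{id}$.*

In (2) and (3) the compositions carry the bounding cochains constructed in [F]. Items (2)–(4) are proved in Section 4, and item (1) in Sections 5 and 6.

Let $\overline{\mathfrak{Fuk}}(X)\subset\mathcal D(X)$ be the full subcategory of $d$-limits of objects $[K]$.

**Corollary 1.3.** *There is a $\mathcal V$-linear $(\infty,2)$-category $\mathfrak W$ whose objects are the compact symplectic manifolds and for which $\mathfrak W(X,Y)\simeq\overline{\mathfrak{Fuk}}(-X\times Y)$. Its identities are the diagonals, and its composition of 1-morphisms is geometric composition whenever that is good. The assignment $X\mapsto\overline{\mathfrak{Fuk}}(X)$, $K\mapsto W_K$ is a 2-functor which is fully faithful on morphism categories.*

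This is a precise form of [F, Informal Summary 1.2]. Theorem 1.2 has the following further consequences, proved in Section 6.

**Theorem 1.4.** *Let $X$ and $Y$ be compact symplectic manifolds.*

1. *$\mathcal D(X\times Y)\simeq\mathcal D(X)\otimes_{\mathcal V}\mathcal D(Y)$, and $\mathcal D(-X)$ is dual to $\mathcal D(X)$.*
2. *$\mathcal D(X)$ is smooth and proper: its evaluation and coevaluation have continuous right adjoints.*
3. *The Hochschild cochain algebra $\mathrm{End}(\mathrm{id}_{\mathcal D(X)})$ is $CF(\Delta',\Delta')\otimes R$, for any object $\Delta'$ supported on the diagonal.*
4. *Every $\mathcal V$-linear functor $\overline{\mathfrak{Fuk}}(X)\to\overline{\mathfrak{Fuk}}(Y)$ has a kernel $M\in\mathcal D(-X\times Y)$ with the following property. For all $E,\varepsilon>0$, multiplication by $T^\varepsilon$ on $M/T^E$ factors through a finite twisted complex of Lagrangian correspondences.*

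By [FOOO2, Theorem 1.9], proved there in the singular chain model, the Floer cohomology ring of the diagonal with a suitable bounding cochain is the quantum cohomology of $X$. So (3) is a version of Kontsevich's conjecture [Ko] on Hochschild cohomology. Item (2) is the hypothesis under which the cobordism hypothesis [Lu2] produces a framed extended two-dimensional field theory.

The geometric content of Theorem 1.2(1) is that product Lagrangians generate $\mathcal D(X\times Y)$. To prove this we apply the functors of [F] to correspondences out of a torus. They show that the envelope of a family of Lagrangians is generated by the members of the family. The only nonconstant curves we count are rectangles on the 2-torus.

**Remark 1.5.**

1. Wehrheim and Woodward [WW] constructed a cohomological 2-category in the monotone case, and the associated $A_\infty$ functors are due to [MWW]. A program for higher coherence through figure eight bubbles is described in [BW, AB]. Here higher coherence is inherited from composition of functors.
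2. The use of a resolution of the diagonal by products goes back to Abouzaid and Smith [AS]. Results of the type of Theorem 1.4(2),(3) are known when the open-closed map hits the unit; see [Ga] for Liouville manifolds and [AFOOO] for compact ones. We need no such hypothesis. Our generators are displaceable, so it is essential that $T$ is not inverted.
3. Tamarkin [Ta] built a microlocal category of a compact integral symplectic manifold out of Darboux balls. Duality and Hochschild cohomology for Tamarkin categories of open subsets of cotangent bundles are treated in [KSZ]. The Whitney spheres of §5.4 imitate the lens-shaped test sheaves of [GV].
4. Fukaya [F2] constructed limits of filtered $A_\infty$ categories under a separability assumption and observed the relevance of almost mathematics [GR]; see also [KZ]. Ambrosioni, Biran and Cornea [ABC] proved approximate generation for cotangent disk bundles, $S^2$ and $T^2$. Lemma 5.3 uses their configuration of curves on $T^2$.

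## 2 Lagrangian Floer theory and Lagrangian correspondence: Review

### 2.1 Conventions

A symplectic manifold is compact and connected, and carries a background datum $V$ [F, Definition 3.4]. A point is allowed. We write $-X$ for $(X,-\omega)$ with background datum $V\oplus TX$, and identify background data which differ by a summand $V'\oplus V'$. The categories of $-X$ are opposite to those of $X$ [F, Theorem 3.54].

A *brane* is a compact, oriented, relatively spin immersed Lagrangian with clean self-intersection. It may be disconnected or empty. An *object* is a brane with a gauge equivalence class of bounding cochains. Reversing the orientation amounts to a shift. A finite set of branes or objects is *clean* if any two members intersect cleanly.

We read $\mathfrak m_2(x,y)$ as the composition $x\circ y$. Thus the Yoneda functor $K\mapsto CF(K,-)$, with values in right modules, is covariant.

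### 2.2 The results we use

The following are proved in [F].

**(F1)** [Theorems 3.49, 14.4]. A finite clean collection $\mathbb L$ of branes determines a strict unital filtered $A_\infty$ category $\mathfrak{Fukst}(X,\mathbb L)$ over $\Lambda_0$. Up to homotopy equivalence it is independent of choices, and hence is a full subcategory of the category of any larger clean collection. The corresponding statements hold for the constructions below [§14.4]. Each $CF(K,K')$ is a deformation of the de Rham complex of $K\times_XK'$, and so is homotopy equivalent to a finite free complex.

**(F2)** [Theorem 15.5]. Let $\varphi_F$ be the time-one map of a Hamiltonian $F$, and let $K$ be an object. Then $\varphi_FK$ is unobstructed. If $\{K,\varphi_FK\}$ is clean, then $d(K,\varphi_FK)\le\int_0^1\operatorname{osc}F_t\,dt$ for a suitable bounding cochain on $\varphi_FK$.

**(F3)** [Theorems 5.25, 6.3, 7.3]. Let $\mathbb L_X,\mathbb L_Y,\mathbb L_{XY}$ be clean collections in $X$, $Y$, $-X\times Y$, such that all products $L\times N$ meet all $K\in\mathbb L_{XY}$ cleanly. There is a tri-module $\mathfrak M_K(L,N)$, with operations $\mathfrak n$, which is a left module in $K$ and $L$ and a right module in $N$.

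If $K\circ L$ is good, it is canonically an object. If moreover it belongs to $\mathbb L_Y$, then $x\mapsto\mathfrak n(\mathbf 1;x)$ is an equivalence $CF(K\circ L,-)\to\mathfrak M_K(L,-)$. Here $\mathbf 1$ is the function $1$ on the diagonal component. In particular, $d(K_1\circ L,K_2\circ L)\le d(K_1,K_2)$ when both pairs are clean.

**(F4)** [Theorem 16.9, Proposition 16.11, Lemma 16.13]. Products of objects are objects, and $(L,N)\mapsto L\times N$ extends to an $A_\infty$ bi-functor. The cycle $\mathbf 1\in\mathfrak M_{L\times N}(L,N)$ induces an equivalence of bimodules
$$CF(-,L)\otimes CF(N,-)\to\mathfrak M_{L\times N}.$$
For each product $P$, the map $x\mapsto\mathfrak n(x;\mathbf 1)$ is an equivalence $CF(P,L\times N)\to\mathfrak M_P(L,N)$.

**(F5)** [Theorem 8.2, Propositions 8.7, 8.11, 10.10, Theorem 9.1]. For $K\subset-X_1\times X_2$, $K'\subset-X_2\times X_3$ and $K''\subset-X_1\times X_3$ there is a tri-module $CF(K'';K,K')$. Its construction in [F, §8.2] uses only the cleanness of the three collections and of the triple fiber products.

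If $K'\circ K$ is good, it has a unique bounding cochain making $\mathbf 1$ a cycle, and it then represents $CF(-;K,K')$. Suppose in addition that $\mathbb L_1,\mathbb L_2,\mathbb L_3$ are clean, and that $K\circ\mathbb L_1\subset\mathbb L_2$ and $K'\circ\mathbb L_2\subset\mathbb L_3$ with all these compositions good. Then
$$\mathfrak M_K\otimes_{\mathfrak{Fukst}(X_2,\mathbb L_2)}\mathfrak M_{K'}\simeq\mathfrak M_{K'\circ K}.$$

We also use three features of the way these structures are defined.

**(C1)** [F, §3.3]. Modulo $T^E$, the operations are defined by integration over perturbations of the moduli spaces of energy less than $E$. Any admissible system of sufficiently small perturbations may be used, and the extension to higher energy does not change it. For small perturbations, the output is supported near the image of the evaluation map. A regular value attained once by a regular moduli space is counted with multiplicity $\pm1$.

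**(C2)** [F, Remark 3.44, Proposition 6.12, Lemma 8.10]. Modulo the maximal ideal $\Lambda_+$, only constant maps contribute. The differential is $\pm d$. An operation with the two inputs $\mathbf 1$ and $x$ returns $\pm x$, with a sign depending only on degrees. In [F] this is recorded for one position of $x$; the moduli spaces of constant maps are the same for the other positions.

**(C3)** [F, Lemma–Definition 3.10, Lemmas 3.11, 6.7]. The relative spin structure of $K\circ L$ is determined by tangent spaces and relative spin structures along the fiber product. Hence it varies continuously in families of transversal fiber products, and $(K\times N)\circ L=(K\circ L)\times N$ as branes.

### 2.3 General position

**Lemma 2.1.** *Let $K\subset-X_1\times X_2$ and $K'\subset-X_2\times X_3$ be branes. For a $C^\infty$ open and dense set of pairs of Hamiltonian diffeomorphisms $(\Phi,\Phi')$, the composition $\Phi'K'\circ\Phi K$ is good and transversal to a given finite set of compact immersed submanifolds. If $X_1$ is a point, the same holds with $\Phi=\mathrm{id}$.*

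*Proof.* Let $\hat K$ and $\hat K'$ be the self fiber products of the perturbed branes, including their diagonal components. They are compact manifolds. We impose two conditions.

- (a) The maps $\hat K\to X_2$ and $\hat K'\to X_2$ are transversal.
- (b) Two branches of the composition which meet with different $X_2$-coordinates meet transversally.

Condition (a) is open and dense, and makes the composition transversal. The self-intersections with equal $X_2$-coordinates form the manifold $\hat K\times_{X_2}\hat K'$. We check that they are clean.

At such a point let $A_1,A_2$ and $A_1',A_2'$ be the tangent spaces of the branches of $K$ and $K'$. Suppose $(\xi,\eta_j)\in A_j$ and $(\eta_j,\zeta)\in A_j'$ for $j=1,2$. Then $(0,\eta_1-\eta_2)\in A_1+A_2=(A_1\cap A_2)^\omega$, and similarly for $K'$. So $\eta_1-\eta_2$ is $\omega$-orthogonal to the projections of $A_1\cap A_2$ and $A_1'\cap A_2'$. These span $TX_2$ by (a), so $\eta_1=\eta_2$, as required.

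Cleanness implies that no other self-intersections occur near this manifold, uniformly under small perturbations. The remaining self-intersections therefore form a compact set, and (a) and (b) together are open.

At a remaining self-intersection, the two branches come from distinct points of $X_1\times X_2$ and from distinct points of $X_2\times X_3$. Cut-off Hamiltonians depending locally on $X_1$ or on $X_3$ alone move one branch in any direction and fix the other. Parametric transversality gives the density of (b). The same Hamiltonians give transversality to the given submanifolds. ∎

## 3 The completed category

### 3.1 Algebraic preliminary

Fix a set of symplectic manifolds which represents every isomorphism class and is closed under products and change of sign. Let $I$ be the set of finite sets of objects of these manifolds. Choose an ultrafilter $\mathcal U$ on $I$ which contains $\{i: K\in i\}$ for each object $K$. Limits in $i$ are taken along $\mathcal U$, and conditions are required only for $\mathcal U$-almost all $i$. Put $R=\Lambda_0^{\mathcal U}$.

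The ideal $\mathfrak a=\bigcup_{\varepsilon>0}T^\varepsilon R$, with $\varepsilon$ real, is flat and satisfies $\mathfrak a\otimes\mathfrak a=\mathfrak a$. Null complexes form the kernel of $C\mapsto\mathfrak a\otimes C/T$, which is a localizing tensor ideal. So $\mathcal V$ is a presentably symmetric monoidal stable $\infty$-category, generated by its unit.

**Lemma 3.1.** *Let $C\in\mathcal V$.*

1. *If $T^\varepsilon$ acts as zero on $C/T$ for all $\varepsilon>0$, then $C=0$.*
2. *If $T^\alpha$ acts as zero on $C/T^\beta$, with $\beta>\alpha\ge0$, then it acts as zero on $C/T$.*
3. *The objects on which a $\Lambda_0$-linear functor to $\mathcal V$ vanishes form a $d$-closed class.*

*Proof.* (1) The functor $C\mapsto H(\mathfrak a\otimes C/T)$ is defined and conservative on $\mathcal V$. Apply it to $C/T$, and note that $(C/T)/T\simeq C/T\oplus C/T[1]$. We find that $\mathfrak a$ annihilates $H(\mathfrak a\otimes C/T)$. This module then vanishes, since $\mathfrak a\otimes\mathfrak a=\mathfrak a$.

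(2) The map $C\to C/T^\beta$ is annihilated by $T^\alpha$, so $T^\alpha=T^\beta f$ for some $f\in\mathrm{End}(C)$. Iterating gives $T^\alpha=T^{\alpha+k(\beta-\alpha)}f^k$. For large $k$ this lies in $T\cdot\mathrm{End}(C)$, which acts as zero on $C/T$.

(3) If $d(A,B)<\varepsilon$ and the functor vanishes on $B$, then $T^\varepsilon$ annihilates its value on $A$. Now use (1). ∎

Let $\mathcal A$ be a small $R$-linear $A_\infty$ category with torsion-free morphism complexes. Put $\mathcal D(\mathcal A)=\mathrm{Mod}(\mathcal A)\otimes_R\mathcal V$. This is the derived category of right modules modulo the modules whose values are null. The $\mathcal V$-valued morphism complex from the module represented by $a$ to a module $M$ is $M(a)$.

By derived Morita theory [To], [Lu1, §4.8] and base change to $\mathcal V$, the category $\mathcal D(\mathcal A)$ has dual $\mathcal D(\mathcal A^{\rm op})$, and
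$$\mathcal D(\mathcal A)\otimes_{\mathcal V}\mathcal D(\mathcal B)\simeq\mathcal D(\mathcal A\otimes\mathcal B),\qquad \mathrm{Fun}(\mathcal D(\mathcal A),\mathcal D(\mathcal B))\simeq\mathcal D(\mathcal A^{\rm op}\otimes\mathcal B).\tag{3.1}$$

Call $M$ *small* if $\mathrm{Hom}(M,-)\colon\mathcal D(\mathcal A)\to\mathcal V$ preserves colimits. Representable modules are small, and $d$-limits of small objects are small by Lemma 3.1(3). The right adjoint of a continuous functor $W$ is $N\mapsto\mathrm{Hom}(W(-),N)$. It is therefore continuous exactly when $W$ sends representable modules to small objects.

### 3.2 Proof of Theorem 1.1

**Definition 3.2.** A family $(K_i)_{i\in I}$ of objects *converges* to $K$ if each pair $\{K,K_i\}$ is clean and $d(K,K_i)\to0$.

A *model* of $X$ is a family $(\mathbb L_i)$ of finite clean collections such that every object of $X$ is the limit of a family $K_i\in\mathfrak{Fukst}(X,\mathbb L_i)$.

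Given a model, let $\mathfrak F(X)$ be the full subcategory of the ultraproduct $\prod_{\mathcal U}\mathfrak{Fukst}(X,\mathbb L_i)$ on the convergent families. Put $\mathcal D(X)=\mathcal D(\mathfrak F(X))$.

Models exist by (F2). Indeed, let $\mathbb L_i$ consist of pairwise transversal Hamiltonian perturbations, of size less than $1/|i|$, of the objects of $X$ which belong to $i$. The same construction enlarges any family of finite clean collections to a model.

Suppose $(K_i)$ and $(K_i')$ are objects of $\mathfrak F(X)$ converging to the same $K$. The triple $\{K,K_i,K_i'\}$ is clean, so $d(K_i,K_i')\to0$. We obtain morphisms in both directions whose composites are multiplication by an element of $R$ dividing every $T^\varepsilon$. Their cones are null. So the two families define isomorphic objects of $\mathcal D(X)$, which we denote by $[K]$.

It follows that enlarging a model does not change $\mathcal D(X)$. Given two models, choose a third which is transversal to both, and form the two unions. This shows that $\mathcal D(X)$, with its objects $[K]$, is independent of the model up to equivalence.

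Finally, let $\mathbb L$ be a finite clean collection, and choose a model with $\mathbb L\subset\mathbb L_i$. By (F1), the ultrapower of $CF(K,K')$ is homotopy equivalent to $CF(K,K')\otimes R$. So the constant families give the required functor. ∎

From now on we fix a model for each $X$. The inequality of (F2) holds in $\mathcal D(X)$ with no cleanness assumption, as one sees by passing through a small generic perturbation of $\varphi_FK$.

### 3.3 Generation

For a set $\mathcal G$ of objects, let $\langle\mathcal G\rangle\subset\mathcal D(X)$ be the smallest subcategory containing them and closed under colimits and shifts. We write $K\in\langle\mathcal G\rangle$ for $[K]\in\langle\mathcal G\rangle$. This holds exactly when every $M\in\mathcal D(X)$ which vanishes on $\mathcal G$ vanishes on $K$.

Generation is transitive, and is preserved by continuous functors and by symplectomorphisms. By Lemma 3.1(3), $\langle\mathcal G\rangle$ is closed under $d$-limits.

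**Lemma 3.3.** *Suppose that for arbitrarily small $\alpha\ge0$ there are $\beta>\alpha$ and a finite $\mathcal B\subset\mathcal G$ with the following properties. The collection $\mathcal B\cup\{K\}$ is clean, and in its category reduced modulo $T^\beta$, the class of $T^\alpha\mathrm{id}_K$ factors through a twisted complex $P$ on $\mathcal B$. Then $K\in\langle\mathcal G\rangle$.*

*Proof.* The Koszul algebra $\Lambda_0[\theta]$ with $d\theta=T^\beta$ is quasi-isomorphic to $\Lambda_0/T^\beta$ and acts on cones of $T^\beta$. So multiplication by $T^\alpha$ on $K/T^\beta$ factors through $P/T^\beta$. If $M$ vanishes on $\mathcal G$, then $T^\alpha$ acts as zero on $M(K)/T^\beta$. Parts (2) and (1) of Lemma 3.1 give $M(K)=0$. ∎

## 4 Correspondence functors and their compositions

### 4.1 Construction

Choose a model of $-X\times Y$ whose $i$-th collection contains all products of members of the $i$-th collections of $X$ and $Y$. By (F4), products of convergent families converge to the products of their limits.

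The ultraproduct of the tri-modules of (F3) is a tri-module over $\mathfrak F(-X\times Y)$, $\mathfrak F(X)$ and $\mathfrak F(Y)$. Tensoring with it gives a continuous functor
$$\Psi\colon\mathcal D(-X\times Y)\to\mathcal D(\mathfrak F(X)^{\rm op}\otimes\mathfrak F(Y))\simeq\mathrm{Fun}(\mathcal D(X),\mathcal D(Y)).$$
Put $W_K=\Psi[K]$. Its bimodule is $\prod_{\mathcal U}\mathfrak M_{K_i}$, for any $K_i\to K$ such that $K_i$ meets the products at stage $i$ cleanly. Comparing models as in §3.2 shows that $W_K$ is well defined up to isomorphism.

**Lemma 4.1.** *The bimodule $\Psi[L\times N]$ is represented by $(L,N)$, and $\Psi$ is fully faithful on the products. In particular, $W_{L\times N}$ takes values in $\langle N\rangle$.*

*Proof.* Let $A_i=CF(L_i',L_i)$ for two convergent families. Perturbing one of the limits shows that, for each $\varepsilon$, the complexes $A_i$ are within distance $\varepsilon$ of a fixed finite free complex. For such a fixed complex, and for any $B_i$, the natural map
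$$\Big(\prod_{\mathcal U}A_i\Big)\otimes_R\Big(\prod_{\mathcal U}B_i\Big)\to\prod_{\mathcal U}(A_i\otimes B_i)$$
is an isomorphism. By Lemma 3.1(3) it is an equivalence in $\mathcal V$ for our $A_i$.

The first equivalence in (F4) now gives representability. By Yoneda's lemma, morphisms out of $\Psi[L\times N]$ are computed by evaluation at $\mathbf 1$. So the second equivalence in (F4) gives full faithfulness. ∎

**Lemma 4.2.** *Let $(\mathbb L_i)$ be any model of $Y$. Let $L_i\to L$ and $K_i\to K$, where $K_i$ meets $L_i\times N$ cleanly for all $N\in\mathbb L_i$. Let $K^\flat$ be an object such that $\{K,K^\flat\}$ is clean and $K^\flat\circ L$ is good. Let $N_i\in\mathfrak{Fukst}(Y,\mathbb L_i)$ converge to $K^\flat\circ L$. Then, for right modules over $\mathfrak{Fukst}(Y,\mathbb L_i)$,*
$$\lim d\big(\mathfrak M_{K_i}(L_i,-),\,CF(N_i,-)\big)\le d(K,K^\flat).$$

*Proof.* By Lemma 2.1 choose Hamiltonian perturbations $K_i^\flat\to K^\flat$, transversal to $K$, $K_i$ and $K^\flat$, such that $K_i^\flat\circ(L\sqcup L_i)$ is good and transversal to $\mathbb L_i$ and to $K^\flat\circ L$. Consider the modules
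$$\mathfrak M_{K_i}(L_i,-),\quad\mathfrak M_{K_i^\flat}(L_i,-),\quad\mathfrak M_{K^\flat_i}(L,-)\simeq CF(K_i^\flat\circ L,-),\quad CF(N_i,-).$$
By (F3), the distances between neighbors are at most $d(K_i,K_i^\flat)$, $d(L_i,L)$ and $d(K_i^\flat,K^\flat)+d(K^\flat\circ L,N_i)$. The limit of the first is at most $d(K,K^\flat)$, and the others tend to zero. ∎

Taking $K^\flat=K$ proves Theorem 1.2(2). For arbitrary $K$ and $L$, Lemma 2.1 provides $K^\flat$ arbitrarily close to $K$. Hence $W_K[L]$ always lies in $\overline{\mathfrak{Fuk}}(Y)$.

### 4.2 Compositions

*Proof of Theorem 1.2(3).* Suppose $N=K'\circ K$ is good, and let $(\mathbb L^j_i)$ be the model of $X_j$.

Use Lemma 2.1 to choose $C^\infty$ small Hamiltonian perturbations $K_i\to K$ and $K_i'\to K'$, transversal to $K$ and $K'$, such that $N_i=K_i'\circ K_i$ is good and transversal to $N$. These conditions persist under further small perturbations. So we may next perturb $K_i$ to make $\hat{\mathbb L}_i^2=\mathbb L_i^2\cup K_i\circ\mathbb L_i^1$ a clean collection. We then perturb $K_i'$ to do the same for $\mathbb L_i^3\cup K_i'\circ\hat{\mathbb L}_i^2$.

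*Step 1: $N_i$ converges to $N$.* Choose very small generic Hamiltonian perturbations $\tilde N$ and $\tilde N_i$ of $N$ and $N_i$. The tri-module of (F5) is then defined on the collections $\{\tilde N,\tilde N_i\}$, $\{K,K_i\}$, $\{K',K_i'\}$. The modules $CF(-;K,K')$ and $CF(-;K_i,K_i')$ over the first collection are within distance $d(K,K_i)+d(K',K_i')$. They are the restrictions of the modules represented by $N$ and $N_i$, and so are as close as we wish to those represented by $\tilde N$ and $\tilde N_i$. Yoneda's lemma gives $d(N,N_i)\to0$.

*Step 2.* By (F5) and Step 1, the bimodule of $W_N$ is the target of the natural bimodule map
$$\Big(\prod_{\mathcal U}\mathfrak M_{K_i}\Big)\otimes_{\mathfrak F(X_2)}\Big(\prod_{\mathcal U}\mathfrak M_{K_i'}\Big)\longrightarrow\prod_{\mathcal U}\Big(\mathfrak M_{K_i}\otimes_{\mathfrak{Fukst}(X_2,\hat{\mathbb L}^2_i)}\mathfrak M_{K_i'}\Big).$$
The source is the bimodule of $W_{K'}W_K$. Evaluate at a pair of objects $(L_i)$, $(L_i'')$ of $\mathfrak F(X_1)$ and $\mathfrak F(X_3)$. The cone of the resulting map is a linear functor of the family of right modules $\mathfrak M_{K_i}(L_i,-)$.

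This functor vanishes on the family $CF(L_i',-)$ for each object $(L_i')$ of $\mathfrak F(X_2)$, since both sides are then $\prod_{\mathcal U}\mathfrak M_{K'_i}(L_i',L_i'')$. By Lemma 4.2, our family is a $d$-limit of families of this kind. So the cone vanishes by Lemma 3.1(3).

For arbitrary $K$ and $K'$, choose small Hamiltonian perturbations with good composition. Since $\Psi$ and composition of functors do not increase distances, the last assertion follows from (F2). ∎

### 4.3 The diagonal

**Lemma 4.3.** *The diagonal of $X$ supports an object $\Delta$ with $\Delta\circ\Delta=\Delta$.*

*Proof.* The diagonal is relatively spin for the background datum of $-X\times X$. Consider the curved version [F, Proposition 8.7] of the tri-module in (F5), with the diagonal and the same curved algebra in all three positions.

Changing the relative spin structure in all three positions by $\tau\in H^1(X;\mathbb Z_2)$ changes the local system of the tri-module by $3\tau=\tau$ [F, Lemma 3.11]. So we may assume this local system is trivial. For the same reason we may orient the diagonal so that $\mathbf 1$ is even.

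We seek $b$ such that $\mathfrak m_0^b=0$ and $\mathfrak n_0^b(\mathbf 1)=0$, where $b$ is inserted in all three positions. We use induction over a discrete monoid for which all the operations are gapped. Suppose both equations hold modulo $T^E$, with $E>0$. Let the forms $o$ and $\nu$ be the coefficients of $T^E$ in their left sides. By (C2), the coefficient of $T^E$ in the $A_\infty$ relation with input $\mathbf 1$ reads
$$\pm d\nu+(\pm o\pm o\pm o)=0$$
in each degree. A sum of three signs is nonzero, so $o$ is exact. Adding a suitable $T^E\beta$ to $b$ makes $o=0$.

The new $\nu$ is then closed. Adding $T^E\beta'$ to $b$, with $\beta'$ closed, keeps $o=0$ and changes $\nu$ by $\pm\beta'\pm\beta'\pm\beta'$. So we can also achieve $\nu=0$. The induction converges to a bounding cochain for which $\mathbf 1$ is a cycle. By the uniqueness in (F5), $\Delta\circ\Delta=\Delta$. ∎

**Lemma 4.4.** *For every object $\Delta'$ supported on the diagonal, $W_{\Delta'}$ is fully faithful.*

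*Proof.* The composition $\Delta'\circ L$ is good and has the same underlying immersion as $L$. Enlarge the model so that it contains every orientation and relative spin structure on each of its members. By [F, Corollary 7.4], $\mathfrak M_{\Delta'}$ is then at each stage the bimodule of an $A_\infty$ functor $\mathcal W$. On cohomology, $\mathcal W$ is determined by
$$\mathfrak n(x;\mathbf 1)=\pm\mathfrak n(\mathbf 1;\mathcal Wx).$$
By (C2), both $\mathfrak n(\,\cdot\,;\mathbf 1)$ and $\mathfrak n(\mathbf 1;\,\cdot\,)$ are isomorphisms modulo $\Lambda_+$, and hence isomorphisms. So $\mathcal W$ is fully faithful. It preserves convergent families, and $W_{\Delta'}$ is the continuous extension of its ultraproduct. ∎

By Lemma 4.3 and Theorem 1.2(3), $W_\Delta W_\Delta\simeq W_\Delta$. Since $W_\Delta$ is fully faithful, $W_\Delta\simeq\mathrm{id}$. This proves Theorem 1.2(4).

## 5 Generation by product Lagrangians

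### 5.1 Statement

**Theorem 5.1.** *The products $L\times N$ generate $\mathcal D(X\times Y)$.*

The proof occupies this section. We begin by showing that generation does not depend on bounding cochains. This is what allows us to use (F3) without computing the bounding cochains it produces.

**Lemma 5.2.** *Let $K$ and $K'$ be objects such that the brane of $K$ is a union of components of the brane of $K'$. Then $K\in\langle K'\rangle$.*

*Proof.* The pair $\{K,K'\}$ is clean. Choose $\beta>0$ smaller than all positive exponents of $T$ in the operations and in the two bounding cochains. The fiber products defining $CF(K,K')$ and $CF(K',K)$ each contain a copy of the domain of $K$. By (C2), the functions $1$ on these copies are cycles modulo $T^\beta$, and their product is the unit of $K$ up to sign. Apply Lemma 3.3 with $\alpha=0$. ∎

Thus in statements about generation we may speak of unobstructed branes. We write $\mathrm{Ham}\cdot L$ for the set of images of such a brane under Hamiltonian isotopies.

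### 5.2 Envelopes of families

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, with coordinates $(s,p)$ and either sign of the standard area form. Put $H_c=\{p=c\}$ and $V_s=\{s\}\times\mathbb R/\mathbb Z$. These circles bound no disks, and we give them zero bounding cochains. For $c,q\in(\mathbb R/\mathbb Z)^m$, we write $H_c$ and $V_q$ for the corresponding products in $\mathbb T^m$.

**Lemma 5.3.** *For all $c$ and $s_0$, the circle $H_c$ is generated by $H_{c+1/3}$ and the circles $V_s$ with $s\in s_0+\mathbb Q$.*

*Proof.* Put $H=H_c$ and $H'=H_{c+1/3}$. For $n\ge3$, let $V_j$, $j\in\mathbb Z/n$, be equally spaced circles from the given family, and put $\alpha=1/(3n)$. Let
$$x_j\in CF(H,V_j),\quad y_j\in CF(V_j,H'),\quad y_j'\in CF(H',V_j),\quad x_j'\in CF(V_j,H)$$
be generators of these rank one modules.

Number the circles so that the rectangle of area $\alpha$ bounded by $H,V_j,H',V_{j+1}$ is holomorphic, with corners $x_j,y_j,y'_{j+1},x'_{j+1}$ in this order. Any other polygon with these corners has area $|(\frac1n+k)(\frac13+l)|$ for integers $(k,l)\ne(0,0)$. This is at least $2\alpha$.

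In the bar resolution of the module $CF(H,-)$, let $P$ be the sum over $j$ of
$$[x_j]\otimes CF(V_j,-),\qquad[x_j|y_j]\otimes CF(H',-),\qquad[x_j|y_j|y_{j+1}']\otimes CF(V_{j+1},-).$$
It is a submodule, because $CF(H,H')=CF(V_j,V_{j+1})=0$. So $P$ is a twisted complex on $H'$ and the $V_j$, with an augmentation $\pi\colon P\to CF(H,-)$.

Consider the elements $u_j=[x_j|y_j|y'_{j+1}]\otimes x'_{j+1}$ and $v_j=[x_j]\otimes x_j'$ of $P(H)$. Modulo $T^{2\alpha}$,
$$du_j=T^\alpha(a_jv_{j+1}+b_jv_j),\qquad\pi(u_j)=T^\alpha g_j,\qquad\pi(v_j)=\theta_j,$$
with $a_j,b_j\in\mathbb R$. Here $\theta_j$ comes from a constant triangle, and is a 1-form on $H$ supported near $H\cap V_j$. The function $g_j$ on $H$ comes from the rectangle, with one additional marked point on its side $I_j\subset H$. Since $\pi$ is a chain map,
$$dg_j=a_j\theta_{j+1}+b_j\theta_j .$$

The moduli space defining $g_j$ is regular, and its evaluation map identifies it with $I_j$. By (C1), $g_j$ is supported near $I_j$, and its value $e_j$ at the midpoint of $I_j$ is $\pm1$. Integrate $dg_{j-1}$ and $dg_j$ from the midpoint of $I_{j-1}$ to that of $I_j$. We obtain
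$$e_{j-1}a_{j-1}\int\theta_j=-1,\qquad e_jb_j\int\theta_j=1 .$$
Hence $e_{j-1}a_{j-1}+e_jb_j=0$, and $u=\sum e_ju_j$ is a cycle modulo $T^{2\alpha}$.

The function $\sum e_jg_j$ is therefore constant, and it equals $1$ at the midpoints. So $\pi(u)$ is $T^\alpha$ times the unit. By Yoneda's lemma, $T^\alpha\mathrm{id}_H$ factors through $P$ modulo $T^{2\alpha}$. Let $n\to\infty$ and apply Lemma 3.3. ∎

**Proposition 5.4.** *Let $S$ be an object of $\mathbb T^m\times Z$ contained in $\{|p_j-c_j|<1/3\text{ for all }j\}$. Suppose that $S\circ H_c$ is good, and that $S\circ V_q$ is good for all $q$ in a set $\Omega$ of full measure. Then $S\circ H_c\in\langle S\circ V_q:q\in\Omega\rangle$.*

*Proof.* Choose $q_0$ with $q_0+\mathbb Q^m\subset\Omega$. By (F4), taking the product with a fixed object extends to a continuous functor. Applying Lemma 5.3 to one factor at a time, we see that $H_c$ is generated by the $V_q$ with $q\in q_0+\mathbb Q^m$, together with products having some factor $H_{c_j+1/3}$. The latter have empty composition with $S$. Apply $W_S$ and Theorem 1.2(2). ∎

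We will use the following special case.

**Situation 5.5.** Let $K$ be an object of $Z$. Let $F\colon\mathbb R\times Z\to\mathbb R$ satisfy $|\partial_sF|<1/3$ and $F(s+1,z)=F(s,z)+c$ for a constant $c$. Write $\varphi^t_{F_s}$ for the flow of the autonomous Hamiltonian $F_s=F(s,\cdot)$.

The image of $H_0\times K$ under the time-one map of $F-cs$ is an object $S$ of $\mathbb T\times Z$. It is parametrized by
$$(s,k)\mapsto\Big(s,\ c-\int_0^1\partial_sF(s,\varphi^t_{F_s}k)\,dt,\ \varphi^1_{F_s}k\Big).$$
Put $K[F]=S\circ H_c$. It is parametrized by the pairs $(s,k)$ at which the integral vanishes.

We have $S\circ V_s=\varphi^1_{F_s}K$, and by (C3) this is an equality of branes. So Proposition 5.4 shows that if $K[F]$ is good, then it is unobstructed and
$$K[F]\in\langle\varphi^1_{F_s}K: s\in\mathbb R\rangle.\tag{5.1}$$

### 5.3 Hamiltonian images of products

**Proposition 5.6.** *Let $L$ and $N$ be objects of $X$ and $Y$. Let $\mathcal P$ be the set of products of a member of $\mathrm{Ham}\cdot L$ with a member of $\mathrm{Ham}\cdot N$. Then $\mathrm{Ham}\cdot(L\times N)\subset\langle\mathcal P\rangle$.*

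*Proof.* Call a function $f(x)+g(y)$ *split*. The flows of split functions preserve $\mathcal P$. Let $\mathcal H$ be the set of time-dependent Hamiltonians $G$ on $X\times Y$ with $\varphi_G\mathcal P\subset\langle\mathcal P\rangle$. It is closed under composition of flows, by transitivity of generation. It is closed under uniform limits, by (F2).

We claim that $u^2/2\in\mathcal H$ for every split $u$ with $\max|u|$ sufficiently small. Choose periodic functions $a,\beta,\psi$ of $s$ as follows.

- The function $\psi$ is Morse, its only critical points are $0$ and $\frac12$, and $|\psi'|<\frac14$.
- Near $0$ we have $\psi=-s^2/2$, $a=s$ and $\beta=0$.
- Near $\frac12$ we have $a=0$ and $\beta=1$.

Let $P\in\mathcal P$, let $v$ be a second split function, and put
$$F=a(s)u+\beta(s)v+\psi(s).$$
Suppose $\max|u|$ and $\max|v|$ are below a bound depending only on $a,\beta,\psi$. Then $|\partial_sF|<1/3$, and the integral in Situation 5.5 can vanish only near $s=0$ and $s=\frac12$.

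Near $0$ the integral is $u(k)-s$. So $s=u(k)$, and the resulting point is $\varphi_u^{u(k)}k=\varphi^1_{u^2/2}k$. Near $\frac12$ the integral is $\psi'(s)$. In both cases it vanishes transversally, and
$$P[F]=\varphi^1_{u^2/2}P\ \sqcup\ \varphi^1_vP .$$
For generic small $v$ the two parts are transversal, so $P[F]$ is good. Deforming $u$ to zero and using (C3), we see that the first part has the relative spin structure transported from $P$. Each $F_s$ is split, so (5.1) and Lemma 5.2 prove the claim.

Now suppose that $A$ and $B$ are autonomous, and that $tA,tB\in\mathcal H$ for all small $t>0$. The map $(\varphi_A^{1/n}\varphi_B^{1/n})^n$ is generated by a Hamiltonian which at each time equals $A+B\circ\varphi_A^{-\tau}$ for some $\tau\in[0,1/n]$. These Hamiltonians converge uniformly to $A+B$. So $A+B$ lies in $\mathcal H$, and so do its positive multiples.

Since $fg=\frac12(f+g)^2-\frac12(f^2+g^2)$, the set $\mathcal H$ contains every finite sum $\sum f_j(x)g_j(y)$. These sums are uniformly dense, so $\mathcal H$ contains every autonomous Hamiltonian. Approximating by Hamiltonians which are piecewise constant in time shows that it contains all Hamiltonians. ∎

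### 5.4 Whitney spheres

Fix $0<r<1/20$. Choose periodic functions $a$ and $w$ with $a(s)=1+s$ for $|s|\le\frac13$ and $w(s)=s^2-r^2$ for $|s|\le\frac14$. We require that $w>0$ for $\frac14\le|s|\le\frac13$, and that $w>\max|a'|$ for $\frac13\le|s|\le\frac12$.

For a smooth function $\rho\colon Z\to[0,1]$ and a small $\lambda>0$, put
$$F=\lambda\Big(a(s)\rho+\int_0^sw\Big),\qquad K_\rho=K[F].$$
Since $\rho$ is constant along its own flow, $K_\rho$ is the map
$$\{(s,k): s^2+\rho(k)=r^2\}\to Z,\qquad(s,k)\mapsto\varphi_\rho^{\lambda(1+s)}k.\tag{5.2}$$
It depends only on the part of $K$ in $\{\rho\le r^2\}$.

**Lemma 5.7.** *Suppose that near $K\cap\{\rho\le r^2\}$, the brane $K$ is embedded and $\rho$ is constant on the fibers of a Weinstein neighborhood. Suppose that $r^2$ is a regular value of $\rho|_K$, and that $\rho|_K$ is Morse–Bott on $\{\rho\le r^2\}$. Then, for small $\lambda$, $K_\rho$ is good and $K_\rho\in\langle\mathrm{Ham}\cdot K\rangle$.*

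*If $\rho|_K$ has exactly one critical point in $\{\rho\le r^2\}$, then $K_\rho$ is a sphere with one transversal double point.*

*Proof.* Zero is a regular value of $s^2+\rho-r^2$, so the composition is transversal. In the Weinstein neighborhood, (5.2) is the union of the graphs of $-\lambda(1\pm\sqrt{r^2-\rho})\,d\rho$, joined along $\rho=r^2$. The two branches meet cleanly along the critical set of $\rho|_K$. So $K_\rho$ is good, and (5.1) applies. In the last case $\{\rho|_K\le r^2\}$ is a disk, and the domain of $K_\rho$ is its double. ∎

We call a sphere of this kind a *Whitney sphere*.

**Lemma 5.8.** *Every symplectic manifold $X$ of dimension $2n>0$ contains an unobstructed Whitney sphere.*

*Proof.* Choose a standard ball $B$ which embeds symplectically in both $X$ and $\mathbb T^n$, and almost complex structures which are standard on $B$. By monotonicity of area there is $E_0>0$ such that every stable polygon of energy less than $E_0$ with boundary in $\frac13B$ stays in $\frac23B$.

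Lemma 5.7, applied to a flat torus, gives unobstructed Whitney spheres in $\mathbb T^n$ inside arbitrarily small neighborhoods of the center of $B$. Choose one, $\Sigma\subset\frac13B$, whose displacement energy is less than a number $c<E_0/3$. Let $b$ be a bounding cochain on it, and let $\mathbf e$ be the unit. By (F2), $T^c\mathbf e=\mathfrak m_1^b(h)$ for some $h$.

Now regard $\Sigma$ as a brane in $X$. The moduli spaces of energy less than $E_0$ are unchanged. By (C1) we may take the curved algebras in $X$ and in $\mathbb T^n$ to agree modulo $T^{E_0}$. So in $X$ we have, with $E=3c$,
$$\mu:=\mathfrak m_0^b(1)\equiv0\mod T^E,\qquad\mathfrak m_1^b(h)\equiv T^c\mathbf e\mod T^{2c}.\tag{5.3}$$

Suppose (5.3) holds for some $E\ge3c$. The $A_\infty$ relations give $\mathfrak m_1^b(\mu)=0$ and
$$\mathfrak m_1^b\,\mathfrak m_2^b(h,\mu)\equiv\pm T^c\mu\mod T^{E+2c}.$$
Put $\beta=\mp T^{-c}\mathfrak m_2^b(h,\mu)$. It is divisible by $T^{E-c}$. The curvature of $b+\beta$ is congruent to $\mu+\mathfrak m_1^b(\beta)$ modulo $T^{2E-2c}$, and so is divisible by $T^{E+c}$. The second congruence in (5.3) is unaffected.

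Thus $b+\beta$ satisfies (5.3) with $E+c$ in place of $E$. The iteration converges $T$-adically to a bounding cochain. ∎

### 5.5 Embedded Lagrangians as envelopes

An *injective point* of a brane is a point of the ambient manifold with exactly one preimage.

**Proposition 5.9.** *Let $K$ be an embedded object of $Z$ of dimension at least $2$. Let $L$ be an object of $Z$ with an injective point. Then $K\in\langle\mathrm{Ham}\cdot L\rangle$.*

*Proof.* Any two germs of embedded Lagrangians in $Z$ are related by a Hamiltonian diffeomorphism. So $K$ is covered by finitely many open sets $U_j\subset Z$ in which it coincides with some $L_j\in\mathrm{Ham}\cdot L$.

Embed $Z$ in a small cube in $(\mathbb R/\mathbb Z)^m$. Precompose with a smooth map $Z\to Z$ which is $C^0$ close to the identity and collapses the fibers of a thin Weinstein neighborhood of $K$. We obtain a map $\iota$ which embeds $K$ and is constant on these fibers.

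Choose a smooth nondecreasing function $\chi$, with values in $[0,1]$, such that $\chi(t)=t$ for $t\le\frac1{100}$ and $\chi$ is constant for $t\ge\frac1{16}$. Put
$$\rho(q,p,z)=\rho_q(z)=\chi\big(\mathrm{dist}(q,\iota z)^2\big)\qquad\text{on }\mathbb T^m\times Z.$$
If the Weinstein neighborhood is thin enough and $r$ is small enough, the following hold.

- (a) Each set $\{\rho_q\le r^2\}$ which meets $K$ lies in some $U_j$.
- (b) Whenever $\{\rho_q|_K\le r^2\}$ is nonempty, it contains exactly one critical point of $\rho_q|_K$, which is a nondegenerate minimum.

For (b) it suffices that $r$ be less than the normal injectivity radius of $\iota(K)$.

The restriction of $\rho$ to $H_0\times K$ is Morse–Bott on $\{\rho\le r^2\}$, with critical set $\{q=\iota k\}$. By Lemma 5.7, $S=(H_0\times K)_\rho$ is an object of $\mathbb T^m\times Z$. It is parametrized by the triples $(s,q,k)$ with $s^2+|q-\iota k|^2=r^2$, and its $p$-coordinate is
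$$p=-2\lambda(1+s)(q-\iota k).$$
For small $\lambda$ it lies in the region required by Proposition 5.4 with $c=0$.

The equation $p=0$ holds exactly when $q=\iota k$ and $s=\pm r$, and it holds transversally. There $d\rho=0$, so $S\circ H_0$ consists of two copies of $K$. Deforming $\iota$ to a constant map deforms $S$ to the product of a Whitney sphere with $K$, through transversal compositions. So by (C3), both copies have the relative spin structure of $K$. Lemma 5.2 gives $K\in\langle S\circ H_0\rangle$.

On the other hand, $S\circ V_q=K_{\rho_q}$ as an immersion. For almost every $q$ we have $\mathrm{dist}(q,\iota K)\ne r$. By (b), $S\circ V_q$ is then empty or a Whitney sphere. In the second case, (a) and (5.2) identify it with $(L_j)_{\rho_q}$ for some $j$. This sphere is simply connected, so it has only one relative spin structure. By Lemmas 5.7 and 5.2, it lies in $\langle\mathrm{Ham}\cdot L\rangle$. Proposition 5.4 now completes the proof. ∎

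### 5.6 Proof of Theorem 5.1

Let $Z$ have positive dimension, and let $L$ be an object of $Z$ with an injective point. We first show that
$$\langle\mathrm{Ham}\cdot L\rangle=\mathcal D(Z).\tag{5.4}$$

The product $L\times L\subset-Z\times Z$ has an injective point. By Propositions 5.9 and 5.6, the object $\Delta$ is generated by the products $L'\times L''$ with $L',L''\in\mathrm{Ham}\cdot L$.

For any object $K$ of $Z$, apply the continuous functor $M\mapsto\Psi(M)[K]$. It sends $[\Delta]$ to $[K]$, by Theorem 1.2(4). It sends $[L'\times L'']$ into $\langle L''\rangle$, by Lemma 4.1. This proves (5.4).

If $X$ or $Y$ is a point, the theorem is trivial. Otherwise, Lemma 5.8 gives unobstructed Whitney spheres $L\subset X$ and $N\subset Y$. By (5.4), $\mathrm{Ham}\cdot(L\times N)$ generates $\mathcal D(X\times Y)$. By Proposition 5.6, its members are generated by products. This completes the proof of Theorem 5.1. ∎

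## 6 Proofs of the main theorems

*Proof of Theorem 1.2(1).* By Lemma 4.1, the continuous functor $\Psi$ is fully faithful on products and sends them to the representable bimodules.

Fix a product $P$. Both $[P]$ and $\Psi[P]$ are small. So the objects $M$ for which
$$\mathrm{Hom}([P],M)\to\mathrm{Hom}(\Psi[P],\Psi M)$$
is an equivalence are closed under colimits and shifts. By Theorem 5.1, they are all objects. Applying Theorem 5.1 again, in the first variable, shows that $\Psi$ is fully faithful. Its image is closed under colimits and contains the representable bimodules, so $\Psi$ is an equivalence. ∎

*Proof of Corollary 1.3.* Presentable $\mathcal V$-linear categories and continuous functors form an $(\infty,2)$-category. Take one object $\mathcal D(X)$ for each $X$, and let $\mathfrak W(X,Y)\subset\mathrm{Fun}(\mathcal D(X),\mathcal D(Y))$ be the full subcategory of $d$-limits of functors $W_K$.

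These subcategories contain the identities, by Theorem 1.2(4). They are closed under composition, by Theorem 1.2(3) and the fact that composition is 1-Lipschitz in each variable. So they define an $(\infty,2)$-category, and $\mathfrak W(X,Y)\simeq\overline{\mathfrak{Fuk}}(-X\times Y)$ by Theorem 1.2(1).

By Lemma 4.2, its 1-morphisms preserve the subcategories $\overline{\mathfrak{Fuk}}(X)$, so restriction is a 2-functor. Since $\overline{\mathfrak{Fuk}}(X)$ consists of small generators of $\mathcal D(X)$, restriction does not change natural transformations between continuous functors. ∎

*Proof of Theorem 1.4.* (1) We may take $\mathfrak F(-X)=\mathfrak F(X)^{\rm op}$. The claims then follow from (3.1) and from Theorem 1.2(1) for $-X$ and $Y$.

(2) The coevaluation sends the unit of $\mathcal V$ to the bimodule of the identity. This bimodule is $\Psi[\Delta]$, which is small because $\Psi$ is an equivalence. The evaluation sends a pair of objects to their morphism complex. By Theorem 1.1 and (F2), this complex is a $d$-limit of finite free complexes, and hence small. So both right adjoints are continuous, by §3.1.

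(3) By Lemma 4.4, $\mathrm{End}(\mathrm{id})\simeq\mathrm{End}(W_{\Delta'})$. By Theorems 1.2(1) and 1.1, the latter is $CF(\Delta',\Delta')\otimes R$.

(4) Let $W$ be the continuous extension of the given functor. It sends representable modules to small objects, so it has a continuous right adjoint, and so does $\mathrm{id}\otimes W$. The kernel $M$ of $W$ is the image of $\Psi[\Delta]$ under $\mathrm{id}\otimes W$. It is therefore small.

Write $M$ as a filtered colimit of finite twisted complexes $P_j$ on $\mathfrak F(-X\times Y)$. Then the map of complexes of $R$-modules
$$\operatorname{colim}\mathrm{Hom}(M,P_j)\to\mathrm{Hom}(M,M)$$
has null cone. After reduction modulo $T^E$, the cohomology of the cone is annihilated by $T^\varepsilon$. So $T^\varepsilon$ times the projection $M\to M/T^E$ factors through some $P_j/T^E$.

Reduce once more modulo $T^E$, and compose with the retraction $(M/T^E)/T^E\to M/T^E$ given by multiplication in the Koszul algebra. We find that $T^\varepsilon\mathrm{id}_{M/T^E}$ factors through the finite twisted complex $(P_j/T^E)/T^E$. ∎

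## 7 Concluding remarks

### 7.1 The coefficients

The ultrapower $R$ is used to assemble the categories of [F], which are compared there only up to homotopy, into one category containing all objects. An ultraproduct of equivalences is an equivalence, so no coherence between different stages is needed, and neither is separability. We have not proved the theorems with $\Lambda_0$ in place of $R$.

The passage to $\mathcal V$ is used more essentially. Completion is used in Lemma 5.2, and the vanishing of infinitesimal torsion is used in Lemma 5.3.

### 7.2 Relation to other constructions

We have identified the composition of $\mathfrak W$ with that of [F] on 1-morphisms. We have not compared horizontal composition of 2-morphisms with the composition bi-functor of [F], nor the associator of $\mathfrak W$ with the double pants transformation of [F, §11] or with the structure proposed in [AB].

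Likewise, we have not compared the equivalence of Theorem 1.4(3) with the closed-open map of [AFOOO], or $\mathcal D(X)$ with the microlocal category of [Ta].
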